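\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\F{\mathbb F}
\newcommand\G{\Gamma}
\newcommand\cD{\mathbf D}
\newcommand\cA{\mathcal A}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Sol}{Sol}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\begin{document}

\title[Quasi-isometries of metabelian groups]{Quasi-isometries and rigidity of metabelian groups of Krull dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated group quasi-isometric to a metabelian group of Krull dimension at most one is elementary amenable. The class contains the finitely generated subgroups of the affine group of any global field, and of any finite product of such groups. The result follows from a description of quasi-isometries: each one acts on heights by an affine map, up to bounded error. The proof treats real, $p$-adic and positive characteristic directions together, in any rank. When the commutator subgroup is torsion we also obtain the quasi-isometry classification. If there are no neutral directions, we show in that case that every quasi-isometric group virtually acts geometrically on a horocyclic product of trees.
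\end{abstract}

\maketitle

\section{Introduction and statements of rigidity results}

Eskin, Fisher and Whyte \cite{EFW} conjectured that a group quasi-isometric to a polycyclic group is virtually polycyclic. They proved this for $\Sol$, and they proved a parallel theorem for lamplighter groups \cite{EFW1,EFW2}. Peng \cite{P} treated a class of abelian-by-abelian Lie groups of higher rank. The full conjecture was settled in a recent preprint of OpenAI \cite{O}.

Much less is known about solvable groups that are not polycyclic. Virtual solvability is not a quasi-isometry invariant \cite{D}, so the natural conclusion to seek is elementary amenability. Apart from the lamplighters, the closest earlier results concern the solvable Baumslag--Solitar groups \cite{FM1,FM2}, finitely presented abelian-by-cyclic groups \cite{FM3}, the groups of Taback and Whyte \cite{TW}, and the higher rank lamplighters of Dymarz, Peng and Taback \cite{DPT}.

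Let $\G$ be a finitely generated metabelian group, and put $A=[\G,\G]$. We say that $\G$ has \emph{Krull dimension at most one} if the ring $\Z[\G/A]/\Ann A$ does. By a theorem of Jacoboni \cite{J}, these are the metabelian groups whose return probability is at least of order $\exp(-n^{1/3})$. Examples are the metabelian groups of finite Pr\"ufer rank, the lamplighters with finite abelian lamps, and the finitely generated subgroups of $\prod_i(K_i\rtimes K_i^\times)$ for any finite family of global fields $K_i$.

\begin{theorem}\label{thm:main}
Let $\G$ be a finitely generated metabelian group of Krull dimension at most one, and let $\Lambda$ be a finitely generated group quasi-isometric to $\G$. Then a finite index subgroup of $\Lambda$ has a homomorphism to some $\Z^m$ whose kernel is locally virtually nilpotent. In particular $\Lambda$ is elementary amenable.
\end{theorem}

More can be said when $A$ is torsion. Let $\alpha_1,\dots,\alpha_k$ be nonzero linear forms on $\R^d$ with sum zero, no two of them positively proportional. Let $n_1,\dots,n_k\ge2$ be integers. Let $T_i$ be the tree in which each vertex has one upward edge and $n_i$ downward edges, all of length $\log n_i$, and let $b_i$ be its height function. Give
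\[
X(\alpha,n)=\{(q,x_1,\dots,x_k)\in\R^d\times T_1\times\dots\times T_k:\ b_i(x_i)=\alpha_i(q)\text{ for all }i\}
\]
its path metric. We call it a \emph{horocyclic product} of the $T_i$.

\begin{theorem}\label{thm:torsion}
Let $\G$ and $\G'$ be as in Theorem \ref{thm:main}, with torsion commutator subgroups.
\begin{enumerate}
\item $\G$ is quasi-isometric to some $X(\alpha,n)$, and $\G'$ to some $X(\alpha',n')$.
\item $\G$ and $\G'$ are quasi-isometric if and only if $d=d'$ and there are $M\in GL_d(\R)$ and a bijection $i\mapsto j$ such that $\alpha_j'\circ M=\alpha_i$, and $n_i$ and $n_j'$ are powers of a common integer.
\item Suppose that the $\alpha_i$ span $(\R^d)^*$. Then every finitely generated group quasi-isometric to $\G$ has a finite index subgroup acting properly and cocompactly by isometries on a horocyclic product of $k$ trees of bounded valence.
\end{enumerate}
\end{theorem}

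\noindent{\bf Remarks:}
\begin{enumerate}
\item For $d=1$ and $k=2$, Theorem \ref{thm:torsion} recovers the classification and rigidity of lamplighter groups from \cite{EFW}.
\item Let $K$ be a global function field, and let $S$ be a set of $k\ge2$ places. By Theorem \ref{thm:torsion}, the quasi-isometry type of $\mathcal O_S\rtimes\mathcal O_S^\times$ records exactly $k$ and the characteristic of $K$.
\item These results fall short of a theorem for all metabelian groups. The proof needs boxes whose volume is exponential in their width, and this fails in Krull dimension at least two. They also do not contain the theorem of \cite{O}, where the exponential radical need not be abelian.
\item We follow the strategy of \cite{EFW}: differentiate at large scales, show that heights are respected up to sublinear error, and then make the error bounded. From \cite{O} we take the use of profiles of sheets and of an accessible volume function, the idea of bounding the error by boundary measures, and the passage from bounded height to elementary amenability. Boxes at different scales are compared here by the branching argument of Lemma \ref{lem:change}.
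\end{enumerate}

\section{Quasi-isometries are height respecting}

We work with locally compact groups. Haar measure is written $|\cdot|$.

\begin{defn}\label{def:model}
A \emph{model} is a group $G=U\rtimes D$ with the following structure.
\begin{enumerate}
\item $D$ is a closed cocompact subgroup of a simply connected nilpotent Lie group. The \emph{height} $h\colon D\to V$ is the restriction of a homomorphism of that Lie group onto a real vector space. We extend $h$ to $G$, and write $\|d\|$ for word length in $D$.
\item $U=U_1\times\dots\times U_k$, where each $U_i$ is a $D$-invariant locally compact abelian group. An element $d$ multiplies Haar measure on $U_i$ by $e^{\alpha_i(d)}$, where $\alpha_i\in V^*$ and $\alpha_i(d)$ means $\alpha_i(h(d))$. The $\alpha_i$ are nonzero, span $V^*$ and have sum zero. No two are positively proportional.
\item $U_i$ has an increasing family of compact symmetric neighbourhoods $B_i(s)$ of $0$, for $s\in\R$, which exhausts $U_i$ and is a basis at $0$. For some constant $C$,
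\begin{gather*}
|B_i(s)|\asymp e^s,\qquad B_i(s)+B_i(s)\subset B_i(s+C),\\
d\cdot B_i(s)\subset B_i\bigl(s+\alpha_i(d)+C\log(2+\|d\|)\bigr),
\end{gather*}
and $|B_i(s)+B_i(s')|/|B_i(s)|\to1$ as $s-s'\to\infty$.
\end{enumerate}
\end{defn}

\begin{proposition}\label{prop:model}
Every finitely generated metabelian group of Krull dimension at most one is quasi-isometric to a model.
\end{proposition}

For two models $G$ and $G'$, let $\cA$ be the set of linear isomorphisms $M\colon V\to V'$ such that $\{\alpha_j'\circ M\}_j=\{\alpha_i\}_i$. It is finite.

\begin{theorem}\label{thm:height}
Let $\phi\colon G\to G'$ be a quasi-isometry between models. Then there is $M\in\cA$ such that
\[
|h'(\phi(x))-h'(\phi(1))-Mh(x)|\le C\qquad\text{for all }x\in G.
\]
The constant $C$ depends only on $G$, $G'$ and the quasi-isometry constants.
\end{theorem}

A model has polynomial growth if $k=0$, and exponential growth otherwise. So in proving Theorem \ref{thm:height} we may assume that $k,k'>0$.

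\section{Geometry of the models}

Write the points of $G$ as $ud$, with $u=(u_i)\in U$ and $d\in D$. Since $\sum\alpha_i=0$, the product of the Haar measures of $U$ and $D$ is invariant on both sides. We use the word metric given by $\prod B_i(0)$ and a compact symmetric generating neighbourhood in $D$. The cosets $uD$ are called \emph{sheets}. The \emph{level} of $w\in U_i$ is $\inf\{s:w\in B_i(s)\}$.

Let $\vol Y$ be the measure of the $2$-neighbourhood of a set $Y$. A quasi-isometry changes $\vol$ by a bounded factor. For a compact set $E\subset V$, put
\[
P(E)=\sum_i\max_E\alpha_i .
\]
This quantity is invariant under translation of $E$.

\begin{lemma}\label{lem:geom}
\begin{enumerate}
\item If a path of length $n$ joins $ud$ to $u'd'$, then $u_i'-u_i$ has level at most $\max\alpha_i+C\log(2+n+\|d\|)$. The maximum is taken along the path.
\item If $w\in B_i(s)$, then
\[
\dist(ud,(u+w)d)\le C(s-\alpha_i(d))_++C\log(2+\|d\|).
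\]
\item Consider the paths of length at most $n$ that start at a given point and have heights in $E$. The set of their endpoints has volume at most $C(2+n)^Ce^{P(E)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A step taken at $ud$ changes $u_i$ by an element of $d\cdot B_i(0)$. A sum of $n$ elements of level at most $s$ has level at most $s+C\log(2+n)$. This gives (1).

For $s\ge1$, every element of $B_i(s)$ is conjugate into $B_i(0)$ by an element of $D$ of length $O(s)$. Applying this to $d^{-1}\cdot w$ gives (2).

For (3), translate the starting point to $1$. Then use (1) and the polynomial growth of $D$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:model}]
Pass to a finite index subgroup $\G\supset A$ with $Q=\G/A\cong\Z^d$. Let $m$ be the exponent of the torsion subgroup of $A$. Put $A_0=A/\text{torsion}$ and $A_1=A/mA$. The map $A\to A_0\times A_1$ is injective with finite cokernel. We realize each factor, up to a finite kernel, as a cocompact lattice in a locally compact $Q$-module.

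The space $A_0\otimes\Q$ has finite dimension. For a prime $p$, decompose $A_0\otimes\Q_p$ into primary components for $Q$. Let $W_p$ be the sum of those components on which some eigenvalue is not a unit. Then $W_p=0$ for almost all $p$. The closure of $A_0$ in $A_0\otimes\Q_p$ is the sum of $W_p$ and a compact open subgroup of the remaining components. By strong approximation, $A_0$ is a cocompact lattice in $(A_0\otimes\R)\times\prod_pW_p$.

The support of $A_1$ consists of finitely many points and curves over finite fields. On each curve, the elements of $Q$ have zeros or poles at finitely many places. Choose $t\in Q$ with a zero or a pole at each of these places. Then $A_1$ is a finitely generated module over $R=(\Z/m)[t^{\pm1}]$. Hence it maps, with finite kernel, onto a cocompact lattice in
\[
\bigl(A_1\otimes_R(\Z/m)((t))\bigr)\times\bigl(A_1\otimes_R(\Z/m)((t^{-1}))\bigr).
\]

Let $\hat A$ be the product of all these modules. Split it into primary components $E_v$ for $Q$. On each component the eigenvalues of $q\in Q$ have a single absolute value $e^{\chi_v(q)}$. The components with $\chi_v=0$ form a real vector space $U_0$. Group the other components according to the ray $\R_+\chi_v$. This gives $U=\prod U_i$ and the forms $\alpha_i$ on $V=(Q\otimes\R)/\bigcap\ker\chi_v$.

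The sets $B_i(s)$ are products of sets in the components. In a real component we take Euclidean balls, with radii scaled according to $\chi_v/\alpha_i$. In any other component, $\chi_v(Q)$ is cyclic; let $q_v\in Q$ map to its positive generator. The elements of $\ker\chi_v$ and $q_v^{-1}$ act integrally, so they map some compact open subgroup into itself. We take the translates of this subgroup by the powers of $q_v$. Condition (3) of Definition \ref{def:model} follows. In the non-real components it holds without the logarithm.

Let $G_0$ be the pushout of $\G$ along $A\to\hat A$. Up to a finite kernel, $\G$ is a cocompact lattice in $G_0$. So $G_0$ is unimodular, and $\sum\alpha_i=0$. If $q-1$ is invertible on $E_v$ for some $q\in Q$, then $H^2(Q;E_v)=0$. Therefore $G_0=(U\times U_0')\rtimes D_1$, where $U_0'$ is the sum of the non-unipotent components of $U_0$ and $D_1$ is nilpotent.

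The semisimple part of the action of $Q$ on $U_0'$ preserves a Euclidean ball. Replacing that action by its unipotent part therefore does not change the Cayley graph defined using this ball. After the replacement, $D=U_0'\rtimes D_1$ is a nilpotent extension of $\Z^d$ by a vector group. It is thus closed and cocompact in a simply connected nilpotent Lie group, and $U\rtimes D$ is a model.
\end{proof}

\section{Proofs}

\subsection{Profiles of sheets}

We may assume that $\phi$ and a coarse inverse $\bar\phi$ are Borel. Put $f=h'\circ\phi$. Constants may depend on the two models and on the quasi-isometry constants.

Until the end of \S\ref{sec:change} we work in an ultrapower. We fix an infinite number $r$ and an internal quasi-isometry $\phi$ with the given constants, normalized so that $\phi(1)=1$. The notation $o(r)$ means that the quotient by $r$ is infinitesimal. Probabilities are Loeb measures, for which Fubini's theorem holds \cite{K}. By underspill, an $o(r)$ estimate valid for every infinite $r$ and every such $\phi$ is a uniform asymptotic estimate for standard quasi-isometries.

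Let $\cD$ be the asymptotic cone of $D$ at scale $r$. It is a Carnot group \cite{Pa1}, with first layer $\mathfrak v$ say. An element $d$ with $\|d\|=O(r)$ defines a point $[d]\in\cD$. The height induces a homomorphism $h$ of $\cD$ onto $V$. For $u\in U$ at distance $O(r)$ from $1$, the \emph{profile} of the sheet $uD$ is the Lipschitz map
\[
\sigma_u\colon\cD\to V',\qquad\sigma_u([d])=\st\bigl(f(ud)/r\bigr).
\]
By Lemma \ref{lem:geom}(2), if $u-u'\in B_i(sr)$ and $p=[d]$, then
\begin{equation}\label{eq:agree}
\dist(ud,u'd)\le C(s-\alpha_i(p))_+\,r+o(r).
\end{equation}
In particular $\sigma_u=\sigma_{u'}$ on the half-space $\{\alpha_i\ge s\}$.

For $e\in\R^k$, put
\[
\Omega(e)=\prod_iB_i(e_ir),\qquad E(e)=\{q\in V:\alpha_i(q)<e_i\text{ for all }i\}.
\]
A \emph{box} is a translate $u_0+\Omega(e)$, where $u_0$ is at distance $O(r)$ from $1$ and $E(e)\ne\emptyset$. Fix a box, and let $u$ be uniformly distributed in it. The last condition of Definition \ref{def:model} has the following consequence, which we use repeatedly. \emph{If $s_i<e_i$ for all $i$, then adding an independent element of $\Omega(s)$ does not change the law of $u$.}

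\subsection{Differentiation}

Let $O$ be a ball in $\cD$ whose closure lies in $h^{-1}(E(e))$. Let $x=ud$, where $d$ is independent of $u$ and is uniform in an internal set representing $O$. For any point $y$ write $u_y$ and $p_y$ for its $U$-coordinate and its image in $\cD$.

By Pansu's theorem \cite{Pa2}, $\sigma_u$ is almost surely differentiable at $p_x$. Its derivative $L_x$ is a homomorphism $\cD\to V'$, which we also regard as a linear map on $\mathfrak v$. The next lemma says that $L_x$ governs $f$ on nearby sheets as well.

\begin{lemma}\label{lem:diff}
Fix $C_0$ and $\epsilon>0$, and let $\rho>0$ be sufficiently small. Let $y$ be a random point, coupled with $x$, such that $\dist(x,y)\le C_0\rho r$. Suppose that the density of $y$ with respect to Haar measure is at most $C_0$ times the constant density of $x$. Then, with probability at least $1-\epsilon$,
\[
\bigl|(f(y)-f(x))/r-L_x(p_x^{-1}p_y)\bigr|\le\epsilon\rho .
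\]
\end{lemma}

\begin{proof}
Call $s\in(\rho\Z)^k$ \emph{admissible} at $p$ if $|s_i-\alpha_i(p)|\le C_1\rho$ for all $i$. There are boundedly many such $s$. By Lemma \ref{lem:geom}(1), we can choose $C_1$ so that there is always an $s$ which is admissible at both $p_x$ and $p_y$, and for which $u_y-u_x\in\Omega(s_1-\rho,\dots,s_k-\rho)$. Choose $C_2$ so that $\dist(p_x,p_y)\le C_2\rho$, and so that whenever $s$ is admissible at $p$, each set $B(p,C_2\rho)\cap\{\alpha_i\ge s_i\}$ contains a ball of radius $\rho$.

Fix $\eta>0$. Call $(u,p)$ \emph{good} if $\sigma_u$ is within $\eta\rho$ of its first order approximation at $p$, on the ball $B(p,C_2\rho)$. Let $p$ range over a ball $O^+$ slightly larger than $O$. The probability that $(u,p)$ is good tends to $1$ as $\rho\to0$.

Let $s$ be admissible at $p$, and let $w$ be uniform in $\Omega(s)$. Each of the elements
\[
u,\quad u+w_1,\quad u+w_1+w_2,\quad\dots,\quad u+w
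\]
has the law of $u$. By \eqref{eq:agree}, consecutive profiles in this list agree on a ball of radius $\rho$ inside $B(p,C_2\rho)$. If all are good at $p$, their first order approximations are therefore $C\eta\rho$-close on $B(p,C_2\rho)$. In that case
\begin{equation}\label{eq:stable}
|\sigma_{u+w}-\sigma_u|\le C\eta\rho\quad\text{on }B(p,C_2\rho).
\end{equation}

Call $(u,p)$ \emph{stable} if it is good and, for each admissible $s$, \eqref{eq:stable} holds for at least two thirds of all $w$. By Markov's inequality, the probability of stability tends to $1$ as $\rho\to0$. Almost surely $u_y$ lies in the box and $p_y\in O^+$. By the density assumption, both $x$ and $y$ are stable with probability tending to $1$.

Suppose that they are, and take $s$ as in the first paragraph. The sets $u_x+\Omega(s)$ and $u_y+\Omega(s)$ coincide up to a null set. So some sheet satisfies \eqref{eq:stable} for both points. Hence $|\sigma_{u_y}(p_y)-\sigma_{u_x}(p_y)|\le2C\eta\rho$. Since $x$ is good, the lemma follows on taking $\eta$ small.
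\end{proof}

\subsection{Volume and slopes}

\begin{lemma}\label{lem:slope}
Almost surely $L_x=M\circ h$ for some $M\in\cA$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a broken horizontal line in $\cD$ starting at $1$. Choose a path in $D$ that represents $\gamma$ dilated by $\rho$. Let $d_i$ be a point of this path where $\alpha_i$ is largest, and let $w_i$ be uniform in $d_i\cdot B_i(0)$, independently of $x$. Follow the path, inserting the generator $d_i^{-1}\cdot w_i$ at $d_i$. This gives a random path in $G$ of length $O(\rho r)$. For any set of half of all values of $w$, the corresponding endpoints have volume at least $e^{\rho rP(h\gamma)-o(r)}$.

Mark finitely many points $g$ on the random path, at spacing $\epsilon\rho r$. Right translation preserves Haar measure, so Lemma \ref{lem:diff} applies to each $y=xg$. Take $\rho$ small. Then for all $x$ outside a set of probability $\epsilon$, and for half of all $w$, the following holds. The path translated to $x$ has a $\phi$-image whose heights lie within $C\epsilon\rho r$ of $f(x)+\rho rL_x(\gamma)$. Lemma \ref{lem:geom}(3) gives $P(h\gamma)\le P'(L_x\gamma)+C\epsilon$. Let $\epsilon\to0$, and use a countable dense set of lines $\gamma$. Almost surely,
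\begin{equation}\label{eq:volume}
P(h\gamma)\le P'(L_x\gamma)\quad\text{for all }\gamma .
\end{equation}

For a segment with nonzero height change, $P(h\gamma)>0$. Hence $\ker L_x\subset\ker h$ in $\mathfrak v$, and $\dim V\le\dim V'$. The same argument for $\bar\phi$ gives equality of dimensions. So $L_x=M\circ h$ with $M$ invertible, and $P(E)\le P'(ME)$ for all polytopes $E$.

For the reverse inequality, form a random path in $G'$ in the same way, from a broken line $\gamma'$. For each marked point $g'$, put
\[
y=\bar\phi\bigl(\phi(x)a'g'\bigr)a,
\]
where $a'$ and $a$ are independent and uniform in the balls of radius $2$ about the identity. The density of $\phi(x)a'$ is at most a constant times that of $x$. The same then holds for $\phi(x)a'g'$ and for $y$. By Lemma \ref{lem:diff}, $h(y)-h(x)$ is within $C\epsilon\rho r$ of $M^{-1}h'(g')$ with high probability. Counting endpoints as before gives $P'(h'\gamma')\le P(M^{-1}h'\gamma')$.

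Thus $\sum_i\max_E\alpha_i=\sum_j\max_E\alpha_j'M$ for every polytope $E$. Choose $E$ with a facet normal to each of the forms involved, and move one facet at a time. This shows that $M\in\cA$.
\end{proof}

\subsection{Sheets do not fold}

\begin{lemma}\label{lem:affine}
For almost every $u$ in the box there is an affine map $A_u\colon V\to V'$, with linear part in $\cA$, such that $\sigma_u=A_u\circ h$ on $h^{-1}(E(e))$.
\end{lemma}

\begin{proof}
Let $\sigma$ lie in the support of the law of $\sigma_u$, for the topology of uniform convergence on compact sets. Let $\gamma$ be a horizontal segment in $h^{-1}(E(e))$, from $p=[d]$ to $p'=[d']$. We first show that
\begin{equation}\label{eq:segment}
P(h\gamma)\le P'(\sigma\gamma).
\end{equation}
Let $I=\{i:\alpha_i(p)>\alpha_i(p')\}$, and let $w$ be uniform in $\prod_{i\in I}B_i(\alpha_i(p)r)$. Fix $\eta>0$. By Fubini, there is a $u$ such that $\sigma_{u+w}$ is $\eta$-close to $\sigma$ on $\gamma$ for a positive proportion of $w$. The corresponding points $(u+w)d'$ have volume at least $e^{rP(h\gamma)-o(r)}$. Each is joined to $ud$ by a path of length $o(r)$, followed by a path in its own sheet along $\gamma$. Apply Lemma \ref{lem:geom}(3) to the images of these paths, and let $\eta\to0$. This gives \eqref{eq:segment}.

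By Lemma \ref{lem:slope}, we may also assume that the derivative of $\sigma$ at almost every $p\in h^{-1}(E(e))$ is $M(p)\circ h$, with $M(p)\in\cA$. Fix $v\in\mathfrak v$ with $\alpha_i(hv)\ne0$ for all $i$. Since $\sum\alpha_j'=0$, almost every segment $\gamma$ in the direction $v$ satisfies
\begin{align*}
P'(\sigma\gamma)&=\sum_j\Bigl(\max_\gamma\alpha_j'\sigma-\alpha_j'\sigma(p')\Bigr)\\
&\le\sum_j\int_\gamma\bigl(\alpha_j'M(\cdot)hv\bigr)_-=\sum_i\int_\gamma(\alpha_ihv)_-=P(h\gamma).
\end{align*}
By \eqref{eq:segment}, equality holds. So along $\gamma$ each function $\alpha_j'\sigma$ first increases and then decreases. In other words, the set
\[
J_v(p)=\{j:\alpha_j'M(p)hv>0\}
\]
can only shrink along $\gamma$, apart from a null set of points. Its cardinality is the number of $i$ with $\alpha_i(hv)>0$, so it is constant along $\gamma$.

The set $J_v(p)$ depends on $v$ only through the chamber of the arrangement $\{\ker\alpha_i\}$ that contains $hv$. So the indicator function of $j\in J_v(p)$ has zero distributional derivative along an open set of horizontal directions. These directions generate the Lie algebra of $\cD$. The function is therefore constant on the connected open set $h^{-1}(E(e))$.

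Two of the $\alpha_i$ that have the same sign on every chamber are equal. Hence $\alpha_j'M(p)$ is independent of $p$ for each $j$. So $M(p)$ is constant, and the lemma follows.
\end{proof}

\subsection{Changing the box}\label{sec:change}

Fix a Euclidean norm on $V$, and put $e_i^0=|\alpha_i|$. Each facet of $E(e^0)$ touches the unit sphere, at a point which lies on no other facet.

\begin{lemma}\label{lem:change}
There is $\delta>0$ with the following property. Let $e$ and $e^+$ be within $\delta$ of $e^0$, and let them agree except possibly in coordinate $i$. Let $u$ be uniform in $u_0+\Omega(e)$. Obtain $u^+$, uniform in $u_0+\Omega(e^+)$, by resampling the $i$-th coordinate of $u$ independently. Then $A_u=A_{u^+}$ almost surely.
\end{lemma}

\begin{proof}
Write $A=A_u$ and $A^+=A_{u^+}$, with linear parts $M$ and $M^+$. Let $q$ be the point where the $i$-th facet of $E(e^0)$ touches the unit sphere. By \eqref{eq:agree}, we have $|A-A^+|\le C\delta$ on a ball of fixed radius about $q$ in that facet. Since $\cA$ is finite and $\delta$ is small, $M=M^+$ on $\ker\alpha_i$.

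Choose $p=[d]$ with $h(p)\in E(e)\cap E(e^+)$ and $|h(p)-q|\le C\delta$. Fix $l\ne i$. There is a constant $c>0$, independent of $\delta$, and a number $s$ such that
\[
\alpha_l(p)+c\le s\le e_l-c,
\]
and the wall $\{\alpha_l=s\}$ meets $E(e)\cap E(e^+)$.

Let $w$ be uniform in $B_l(sr)$. The sheet of $u+w$ has the law of the sheet of $u$, and their profiles agree beyond the wall. So $A_{u+w}=A$ almost surely. Likewise $A_{u^++w}=A^+$. Let $j$ be the index with $\alpha_j'M=\alpha_l$, and let $\tau$ be the value of $\alpha_j'\circ A$ on the wall.

For points $y,y'\in G$, let $\theta_m(y,y')$ be the level of the difference between the $U_m'$-coordinates of $\phi(y)$ and $\phi(y')$, divided by $r$. We take its standard part.

\medskip\noindent\emph{Claim.} Almost surely $\theta_j(ud,(u+w)d)=\tau$.
\medskip

Choose $p_1=[d_1]$ near an interior point of the wall in $E(e)$, with $\alpha_l(p_1)=s-\eta$ for a small $\eta>0$. To join $ud_1$ to $(u+w)d_1$, we can travel to the wall, change sheets there, and return. Lemma \ref{lem:geom}(1), applied to the image of this path, gives $\theta_j\le\tau$ for this pair of points.

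For $m\ne j$, the form $\alpha_m'M$ is not a positive multiple of $\alpha_l$. So we can reach the wall without increasing it. This gives $\theta_m\le\alpha_m'Ah(p_1)$.

Suppose that $\theta_j\le\tau-\eta'$ with positive probability, where $0<\eta'<\eta$. Then for some $u$ this holds for a positive proportion of $w$. The corresponding points $(u+w)d_1$ have volume at least $e^{\eta r-o(r)}$. By the bounds on the $\theta_m$ and the polynomial growth of $D'$, their images have volume at most $e^{(\eta-\eta')r+o(r)}$. This is a contradiction. So $\theta_j=\tau$ almost surely at $p_1$.

Now move from $p_1$ to $p$ on both sheets, within $h^{-1}(E(e))\cap\{\alpha_l<s\}$. There $\alpha_j'Ah<\tau$. So the $U_j'$-coordinates of the images change only by elements of smaller level. This proves the claim.

\medskip
By \eqref{eq:agree}, the points $u^+d$ and $(u^++w)d$ are within $C\delta r$ of $ud$ and $(u+w)d$. Also $\alpha_j'Ah(p)\le\tau-c$. If $\delta$ is small compared with $c$, Lemma \ref{lem:geom}(1) and the claim give
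\begin{equation}\label{eq:branch}
\theta_j\bigl(u^+d,(u^++w)d\bigr)=\tau .
\end{equation}

Suppose that $M\ne M^+$. The map $T=M^{-1}M^+$ has finite order and fixes $\ker\alpha_i$ pointwise, so $\alpha_iT=-\alpha_i$. Since $T$ permutes the forms, $-\alpha_i=\alpha_l$ for some $l$. For this $l$ we have $\alpha_j'M^+=-\alpha_l$. So $\alpha_j'A^+h$ decreases as we travel from $p$ to the wall. Changing sheets at the wall and returning, we find
\[
\theta_j\bigl(u^+d,(u^++w)d\bigr)\le\alpha_j'A^+h(p)\le\tau-c+C\delta .
\]
This contradicts \eqref{eq:branch}.

Hence $M=M^+$. The claim, applied to $u^+$, and \eqref{eq:branch} now show that $\alpha_j'A$ and $\alpha_j'A^+$ agree on the wall. So they are equal. This holds for every $l\ne i$. The forms $\alpha_l$ with $l\ne i$ span $V^*$, because $\sum\alpha_l=0$. Therefore $A=A^+$.
\end{proof}

\begin{proposition}\label{prop:sublinear}
Let $\phi\colon G\to G'$ be a standard quasi-isometry. There is $M\in\cA$ such that, for every $\epsilon>0$,
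\[
|f(y)-f(x)-M(h(y)-h(x))|\le\epsilon\dist(x,y)+C_\epsilon\qquad(x,y\in G).
\]
The constant $C_\epsilon$ depends on $\phi$ only through the quasi-isometry constants.
\end{proposition}

\begin{proof}
First work at an infinite scale $r$. Apply Lemma \ref{lem:change} with $e^+=e$, for $i=1,\dots,k$ in turn. It shows that $A_u$ is almost surely constant on the box. The general case of the lemma shows that this constant does not depend on $e$ near $e^0$.

We may replace $r$ by $tr$ for any real $t>0$. So the constant is the same for all the boxes $u_0+\Omega(te^0)$. For large $t$, such a box coincides with $\Omega(te^0)$ up to a null set. We conclude that one affine map $A$ serves for every $u_0$ and every $t$.

For $x\in G$ and $R\ge1$, let $a(x,R)$ be the mean of $f(xw)$ over $w\in\prod B_i(e_i^0R)$. We have just seen that $a(1,r)$ and $a(1,2r)$ both equal $rA(0)+o(r)$. Any point can be translated to $1$. Thus $a(x,2R)-a(x,R)=o(R)$ as $R\to\infty$, uniformly in $x$ and $\phi$. Also $|a(x,R)-f(x)|\le CR$. Summing over dyadic scales gives
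\begin{equation}\label{eq:mean}
a(x,R)-f(x)=o(R),\quad\text{uniformly in $x$ and $\phi$.}
\end{equation}

Return to the scale $r$, and let $y=u_0d_0$ be at distance $O(r)$ from $1$. Take a large real $t$, and let $w$ be uniform in $\Omega(te^0)$. Then $yw=(u_0+d_0\cdot w)d_0$. The law of $u_0+d_0\cdot w$ is unchanged by adding an independent element of $\Omega(te^0/2)$. So it is a mixture of uniform measures on boxes, and its profile is almost surely $A\circ h$ near $[d_0]$. Hence $a(y,tr)=rA(h(y)/r)+o(r)$. By \eqref{eq:mean}, the same formula holds for $f(y)$.

By underspill, on every ball of sufficiently large radius $R$, the map $f$ is within $\epsilon R$ of an affine function of $h$ with linear part in $\cA$. Take $\epsilon$ small. Since $\cA$ is finite, the linear parts agree for balls of comparable radii that overlap substantially. So they all agree.
\end{proof}

\subsection{From sublinear to bounded error}

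From now on all objects are standard. Let $M$ be given by Proposition \ref{prop:sublinear}. Fix $i$, and let $j$ be the index with $\alpha_j'M=\alpha_i$. The \emph{shadows} of a point $x=ud$ are the sets
\[
S_i(x,c)=u_i+d\cdot B_i(c)\subset U_i .
\]
If $x$ and $x'$ are a bounded distance apart, then $S_i(x',c)\subset S_i(x,c')$, where $c'$ depends only on $c$ and on that distance.

\begin{lemma}\label{lem:boundary}
There is a homeomorphism $F_i\colon U_i\to U_j'$, and there are uniform constants $c$ and $c'$, such that for all $x\in G$
\[
S_j'(\phi x,0)\subset F_i(S_i(x,c))\subset S_j'(\phi x,c').
\]
\end{lemma}

\begin{proof}
Choose $t\in D$ with $\alpha_i(t)<0$. By Proposition \ref{prop:sublinear}, $\alpha_j'$ decreases linearly along the path $\phi(xt^n)$, up to a uniform additive constant. Apply Lemma \ref{lem:geom}(1) on dyadic intervals of $n$, after translating $\phi(x)$ to $1$. It shows that the $U_j'$-coordinate of $\phi(xt^n)$ converges to a point $\xi(x)$. This point lies in a shadow of $\phi(x)$ of uniform size.

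We check that $\xi(ud)$ depends only on $u_i$. Let $x=ud$ and $x'=u'd'$, with $u_i=u_i'$. We join $xt^n$ to $x't^n$ by a path of length $O(n)$ on which $\alpha_i\le-c_1n$, for some $c_1>0$. The $D$-coordinates can be matched, because $\|t^{-n}d^{-1}d't^n\|=o(n)$ in a nilpotent group. For each $l\ne i$, we then move $O(n)$ steps in a direction where $\alpha_l$ increases and $\alpha_i$ decreases, change $u_l$ to $u_l'$, and return.

For large $n$, Proposition \ref{prop:sublinear} gives $\alpha_j'\le-c_1n/2$ on the image of this path. Lemma \ref{lem:geom}(1) then gives $\xi(x)=\xi(x')$. Define $F_i(u_i)=\xi(ud)$.

Every point of $S_i(x,c)$ is the $U_i$-coordinate of a point at bounded distance from $x$. So $F_i$ maps $S_i(x,c)$ into a shadow of $\phi(x)$ of uniform size. Applying this to the points $xt^n$ shows that $F_i$ is continuous.

The quasi-isometry $\bar\phi$ gives a map $\bar F$ in the opposite direction with the same properties. The point $\bar FF_i(u_i)$ lies in shadows of uniform size of all the points $xt^n$. These shrink to $u_i$, so $\bar FF_i$ is the identity. By symmetry so is $F_i\bar F$. The first inclusion in the lemma is the shadow property of $\bar F$.
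\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:height}]
Define a measure on $U_i$ by $m_i(Y)=|F_i(Y)|$. Put $K_i=B_i(c)$ and
\[
g_i(u_i,d)=\log\frac{m_i(u_i+d\cdot K_i)}{|d\cdot K_i|}.
\]
By Lemma \ref{lem:boundary},
\begin{equation}\label{eq:g}
g_i(u_i,d)=\alpha_j'\bigl(f(ud)-Mh(d)\bigr)+O(1).
\end{equation}
Summing over $i$ gives $\sum_ig_i(u_i,d)=O(1)$. The coordinates $u_i$ can be varied one at a time, so $g_i(u_i,d)=g_i(0,d)+O(1)$.

Since $K_i$ is symmetric, Fubini's theorem gives, for all $d,d'\in D$,
\[
\int_{d'\cdot K_i}m_i(v+d\cdot K_i)\,dv=\int_{d\cdot K_i}m_i(v+d'\cdot K_i)\,dv .
\]
Divide both sides by $|d\cdot K_i|\,|d'\cdot K_i|$. We obtain $g_i(0,d)=g_i(0,d')+O(1)$. So each $g_i$ has uniformly bounded oscillation. The forms $\alpha_j'$ span $(V')^*$, and the theorem follows from \eqref{eq:g}.
\end{proof}

\subsection{Deduction of rigidity results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
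By Proposition \ref{prop:model}, there is a quasi-isometry $\psi$ from $\Lambda$ to a model $G$. The maps $\psi\lambda\bar\psi$, for $\lambda\in\Lambda$, are quasi-isometries of $G$ with uniform constants. Their linear parts define a homomorphism from $\Lambda$ to the finite group $\cA$. Let $\Lambda_0$ be its kernel, and put $H=h\circ\psi$. By Theorem \ref{thm:height},
\[
|H(\lambda x)-H(x)-H(\lambda)+H(1)|\le C\qquad(\lambda\in\Lambda_0,\ x\in\Lambda).
\]

The group $\Lambda$ is amenable, because it is quasi-isometric to $\G$. Let $\tau(\lambda)$ be the value of a left invariant mean on the bounded function $x\mapsto H(\lambda x)-H(x)$. Then $\tau\colon\Lambda_0\to V$ is a homomorphism at bounded distance from $H$. Its image is a finitely generated free abelian group.

Let $K$ be a finitely generated subgroup of $\ker\tau$. A word of length $n$ in the generators of $K$ gives a path of length $O(n)$ in $G$. The heights along this path are bounded independently of $n$. By Lemma \ref{lem:geom}(3), $K$ has polynomial growth. By Gromov's theorem \cite{G}, it is virtually nilpotent.
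\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torsion}]
(1) Here the model of Proposition \ref{prop:model} has $D=\Z^d$. Each $U_i$ is totally disconnected, and the logarithm in Definition \ref{def:model}(3) can be omitted. Choose $t_i\in D$ with $\alpha_i(t_i)>0$, and a compact open subgroup $U_i^0$ contained in $t_i\cdot U_i^0$. Its index there is $n_i=e^{\alpha_i(t_i)}$.

The cosets of the subgroups $t_i^m\cdot U_i^0$, for $m\in\Z$, are the vertices of $T_i$. Send $ud$ to $(d,x_1,\dots,x_k)$, where $x_i$ is the point of height $\alpha_i(d)$ on the vertical line given by the cosets containing $u_i$. This map is a quasi-isometry $G\to X(\alpha,n)$.

(2) The trees with branching numbers $n$ and $n^a$ admit a height preserving quasi-isometry. So the condition is sufficient.

Conversely, suppose that $\G$ and $\G'$ are quasi-isometric. Then $d=d'$, because $d$ is the asymptotic dimension of $\G$ \cite{DS}. Theorem \ref{thm:height} provides an isomorphism $V\to V'$ matching the forms, and it lifts to $\R^d$. By that theorem and Lemma \ref{lem:boundary}, each $F_i$ is bilipschitz for the metrics $e^{\mathrm{level}}$. So the $n_i$-adic and the $n_j'$-adic numbers are bilipschitz equivalent. By Cooper's theorem \cite[Appendix]{FM1}, $n_i$ and $n_j'$ are powers of a common integer.

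(3) Keep the notation $\Lambda_0$ and $\tau$ from the previous proof. By Lemma \ref{lem:boundary}, $\Lambda_0$ quasi-acts coboundedly on each $T_i$, fixing the upper end. An element $\lambda$ shifts heights by $\alpha_i\tau(\lambda)+O(1)$.

Mosher, Sageev and Whyte \cite[Theorem 1]{MSW} proved that a cobounded quasi-action on a bushy tree of bounded valence is quasi-conjugate to an isometric action on another such tree. Let $T_i'$ be the resulting tree. The action on $T_i'$ fixes an end, and so it has a Busemann homomorphism with discrete image.

This homomorphism has the same kernel as $\alpha_i\tau$, namely the set of elements with bounded orbits. The two also have the same sign. After rescaling the edges of $T_i'$, they are equal. By coboundedness, the quasi-conjugacy $T_i\to T_i'$ then preserves heights up to bounded error.

Let $\Lambda_0$ act on $\R^d$ by the translations $\tau$. It then acts isometrically on the horocyclic product of the $T_i'$. This action is quasi-conjugate to the quasi-action on $X(\alpha,n)$, so it is proper and cocompact.
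\end{proof}

\end{document}
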